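\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newcommand{\X}{\mathcal X}
\newcommand{\Z}{\mathcal Z}

\begin{document}
\title{The Optimal Length of Quantum CSS Codes\\ with Checks of Weight Four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of minimizing the length $n$ of an $[[n,k,d]]$ qubit CSS code in which every check acts on at most four qubits. Surface codes achieve $n=kd^2$. This was known to be optimal in order when the checks are local in the plane, or when every qubit lies in exactly two checks of each type. Wei, Han, He, Li and Liu conjectured that check weight four alone forces $d=O(\sqrt n)$.

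In this paper, we prove that $kd^2=O(n)$ for every CSS code of check weight four, with no assumption on the geometry or on the qubit degrees. This determines the optimal length up to an absolute constant and proves the conjecture for CSS codes in a stronger form. The bound extends to stabilizer codes in which no qubit is acted on by all three Pauli operators. Together with known constructions, it shows that five is the least check weight of asymptotically good CSS codes. One step of the proof resembles the minimal repair graph argument that Song and Yuen introduced for distributed storage.
\end{abstract}

\begin{IEEEkeywords}
Quantum LDPC codes, CSS codes, check weight, surface codes, local repair.
\end{IEEEkeywords}

\section{Introduction}

A stabilizer code protects $k$ logical qubits by encoding them in $n$ physical qubits. Errors are detected by measuring commuting Pauli operators, called \emph{checks}. The code is a \emph{CSS code} if each check consists only of $X$ operators or only of $Z$ operators. It has \emph{check weight} $w$ if each check acts on at most $w$ qubits. Heavy checks are hard to measure reliably, so one wants $w$ to be as small as possible.

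The surface code has check weight four, and it spends $d^2$ physical qubits per logical qubit to reach distance $d$. We study whether some other code of the same check weight, with arbitrary long-range connections, can do substantially better.

\subsection{Codes with Small Check Weight}
Asymptotically good codes, that is, families with $k,d=\Theta(n)$, exist with bounded check weight \cite{PK}. Weight reduction brings their check weight down to five \cite{Hastings,HLL}. At the other end, check weight three forces bounded distance \cite{AE}, and in fact $d\le2$ \cite{Wang,Wei}.

For check weight four, Wei et al.\ \cite{Wei} proved $k/n\le1/4$ when $d\ge4$, and $k/n\le1/5$ for CSS codes with $d\ge3$. They conjectured that every stabilizer code of check weight four satisfies
\begin{equation}\label{conj}
d=O(\sqrt n).
\end{equation}
The result closest to ours is due to Wang et al.\ \cite{Wang}, who also report unpublished work of Krishna and Tillich on restricted classes. They proved
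\begin{equation}\label{bpt}
kd^2=O(n)
\end{equation}
for CSS codes of check weight four in which every qubit lies in exactly two $X$-checks and exactly two $Z$-checks. Under this hypothesis the qubits are the edges of a graph from the start. The results of \cite{Wang,Wei} leave open whether general CSS codes of check weight four can have linear distance.

\subsection{Bounds under Geometric Assumptions}
Bravyi, Poulin and Terhal \cite{BPT} proved \eqref{bpt} for codes that are local in the plane. For codes from tilings of surfaces with bounded degrees and face lengths, Fetaya \cite{Fetaya} proved \eqref{conj} and Delfosse \cite{Delfosse} proved $kd^2=O(n\log^2k)$. Baspin and Krishna \cite{BK} obtained bounds from small separators in the connectivity graph. None of these hypotheses follows from check weight four, which allows the connectivity graph to contain expanders.

\subsection{Our Contribution}
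One step of our proof resembles a method of Song and Yuen \cite{SY} for storage codes with functional repair. They consider a family of codes closed under local replacement, and choose among all its repair graphs one with the fewest sources. A small set of nodes with too few out-neighbors could be replaced so as to give a better graph. Hence the minimal graph expands, which restricts its local structure enough to bound the code length.

We apply a similar minimality argument to \emph{relations}, that is, families of checks that sum to zero. A check whose syndrome bit can be repaired locally is dropped. Where nothing can be dropped, a limit argument produces infinite relations. Replacement shows that a minimal relation has no nontrivial cut of four qubits or fewer. Two minimal relations of opposite types form a surface of nonnegative curvature, and the cut property forces this surface to contain every check that touches it. The main results are as follows.

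1) There is an absolute constant $C$ such that every $[[n,k,d]]$ CSS code of check weight four satisfies
$$n\ge kd^2/C.$$
This removes the degree hypothesis of \cite{Wang} and proves \eqref{conj} for all CSS codes.

2) The same bound holds for stabilizer codes of check weight four whose checks act on each qubit by at most two of $X,Y,Z$. We do not settle \eqref{conj} for the remaining non-CSS codes.

3) The bound is tight up to the constant for all $k$ and $d$. With \cite{PK,HLL}, it shows that five is the least check weight at which CSS codes can violate \eqref{conj} or \eqref{bpt}.

\subsection{Organization}
Section II defines check systems, local repair and minimal relations. Section III determines the structure of minimal relations. The length bound is proved in Section IV, and its tightness is discussed in Section V. Section VI lists open problems. Two auxiliary proofs are deferred to the appendices.

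\section{Preliminary}
We identify a set of qubits with its indicator vector over $\mathbb F_2$. Thus $y+z$ is the symmetric difference, and $y\cdot z=|y\cap z|\bmod2$ whenever one of the two sets is finite. We say that $y$ \emph{flips} $z$ if $y\cdot z=1$. For a family $c$ of sets in which each qubit occurs finitely often, $\Sigma c$ denotes the sum of its members.

\subsection{CSS codes}
A CSS code is a pair of mutually orthogonal subspaces $S_X,S_Z\subseteq\mathbb F_2^n$. Its dimension is $k=n-\dim S_X-\dim S_Z$, and we always assume $k\ge1$. Its \emph{nontrivial logical operators} are the elements of $S_Z^\perp\setminus S_X$ (type $X$) and of $S_X^\perp\setminus S_Z$ (type $Z$). Its distance $d$ is the least size of such an element. It has check weight four if $S_X$ and $S_Z$ are spanned by sets of size at most four.

\begin{defn}
A CSS code of check weight four is \emph{normal} if $d\ge5$ and neither $S_X$ nor $S_Z$ has an element of size one or two. The \emph{$X$-checks} of a normal code are all the elements of $S_X$ of size three or four. Its \emph{$Z$-checks} are defined likewise.
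\end{defn}

\begin{lem}\label{normal}
From an $[[n,k,d]]$ CSS code of check weight four with $d\ge20$, one can obtain a normal code of length at most $n$, dimension $k$ and distance at least $d/4$.
\end{lem}
\begin{proof}
See Appendix A.
\end{proof}

\begin{lem}\label{degree}
In a normal code, each qubit lies in at most nine checks of each type.
\end{lem}
\begin{proof}
Every set of size one or two flips some $Z$-check. So a qubit $q$ lies in a $Z$-check $B$, and every $X$-check through $q$ contains one of the at most three other qubits $q'$ of $B$. For each such $q'$, some $Z$-check $B'$ contains exactly one of $q,q'$. Every $X$-check through both $q$ and $q'$ contains one of the at most three other qubits of $B'$. Finally, two $X$-checks that share three qubits are equal, because their sum has size at most two. The argument for $Z$-checks is symmetric.
\end{proof}

\subsection{Check systems and local repair}
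\begin{defn}
A \emph{check system} consists of a countable set of qubits and two families $\X,\Z$ of nonempty sets of at most four qubits. We require that $A\cdot B=0$ for all $A\in\X$ and $B\in\Z$, and that the number of checks through a qubit is bounded. Its \emph{qubit graph} joins two qubits if they lie in a common check. A \emph{probe} is a nonempty set of qubits with pairwise distances at most three in this graph.

A finite check system is \emph{marked} if it comes with sets $x_1,\dots,x_k$ orthogonal to $\Z$ and sets $z_1,\dots,z_k$ orthogonal to $\X$, such that $(x_i\cdot z_j)$ is the identity matrix. Its \emph{distance} $\delta$ is the least size of a set that is orthogonal to $\Z$ and flips some $z_i$, or is orthogonal to $\X$ and flips some $x_i$.
\end{defn}

Fix a normal code. With dual bases of logical operators, it is a marked system of distance $d$. In the next definition, probes and graph distances refer to the qubit graph of this code, which has degree at most $54$ by Lemma \ref{degree}. Let $N_R(e)$ be the set of qubits within distance $R$ of $e$.

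\begin{defn}\label{state}
A \emph{state} of the code is a marked system on the same qubits in which $\Z$ consists of all the $Z$-checks orthogonal to some family of probes, and $\X$ consists of all the $X$-checks orthogonal to another family of probes.

For a probe $e$, let $Y(e)$ be the set of members of $\Z$ that $e$ flips. For $R\ge1$, let $\Z_R(e)$ be the set of members of $\Z$ that meet $N_R(e)$. We call $e$ \emph{$R$-repairable} for $\Z$ if $Y(e)\ne\emptyset$ and the following holds: for every set $y$ orthogonal to $\Z_R(e)\setminus Y(e)$, there is $y'\subseteq N_R(e)$ such that $y+y'$ is orthogonal to $\Z_R(e)$. Repairability for $\X$ is defined likewise.
\end{defn}

Thus a syndrome confined to $Y(e)$ can be cleared near $e$. The next lemma shows that the checks of $Y(e)$ can then be dropped at little cost.

\begin{lem}\label{drop}
In a state of distance $\delta$, let $e_1,\dots,e_m$ be $R$-repairable for $\Z$ and at pairwise distance more than $2R+1$. Suppose that $|N_R(e_j)|\le L<\delta$ for all $j$. After deleting $\bigcup_jY(e_j)$ from $\Z$ and suitably changing the $z_i$, we obtain a state of distance at least $\delta/(L+1)$.
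\end{lem}
\begin{proof}
No check meets two of the sets $N_R(e_j)$. Let $W_j$ be the space of subsets of $N_R(e_j)$ orthogonal to $\Z\setminus Y(e_j)$. An element of $W_j$ that is also orthogonal to $Y(e_j)$ flips no $z_i$, because $L<\delta$. So $z_i$ agrees on $W_j$ with some sum $b_{ij}$ of members of $Y(e_j)$. Put $z_i'=z_i+\sum_jb_{ij}$. Then $z_i'$ is orthogonal to every $W_j$ and to $\X$, and it has the same products with $x_1,\dots,x_k$ as $z_i$.

Let $y$ be orthogonal to the remaining members of $\Z$. For each $j$, Definition \ref{state} gives $y_j\in W_j$ that flips the same members of $Y(e_j)$ as $y$. We may take $y_j=\emptyset$ unless $y$ meets $N_R(e_j)$. Then $y^*=y+\sum_jy_j$ is orthogonal to all of $\Z$ and has size at most $(L+1)|y|$. Moreover,
$$y\cdot z_i'=y^*\cdot z_i'=y^*\cdot z_i.$$
So $|y|\ge\delta/(L+1)$ if $y$ flips some $z_i'$. The family $\X$ and the sets $x_i$ are unchanged.
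\end{proof}

\subsection{Minimal relations}
In a check system, a \emph{$Z$-relation} is a possibly infinite subfamily $c\subseteq\Z$ with $\Sigma c=\emptyset$. Subfamilies are added by symmetric difference. Let $\deg_c(q)$ be the number of members of $c$ through $q$. We say that $c$ \emph{covers} $q$ if $\deg_c(q)>0$.

If a possibly infinite set $y$ flips only finitely many members of $\Z$, put
$$\langle y,c\rangle=\sum_{B\in c}y\cdot B\in\mathbb F_2.$$
This is linear in $c$. For finite $c$ it equals $y\cdot\Sigma c$, so
\begin{equation}\label{finite}
\langle y,c\rangle=0\quad\text{for every finite relation }c.
\end{equation}
The same notions apply to $\X$. The following systems will arise as limits of states in which nothing is repairable.

\begin{defn}\label{reduced}
A check system is \emph{reduced} if all its checks have size three or four and the following hold for $\Z$, and likewise for $\X$.
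\begin{itemize}
\item[(R1)] If $c\subseteq\Z$ is any subfamily with $1\le|\Sigma c|\le4$, then $\Sigma c\in\Z$.
\item[(R2)] For every probe $e$ with $Y(e)\ne\emptyset$, there are a set $y$ orthogonal to $\Z\setminus Y(e)$ and a $Z$-relation $c$ with $\langle y,c\rangle=1$.
\end{itemize}
\end{defn}

\begin{defn}\label{minimal}
Enumerate the qubits as $q_1,q_2,\dots$. A relation is \emph{minimal for $y$} if it minimizes $\sum_i2^{-i}\deg_c(q_i)$ among the relations $c$ of its type with $\langle y,c\rangle=1$. It is \emph{minimal} if it is minimal for some $y$.
\end{defn}

\begin{rem}\label{exist}
The relations with $\langle y,c\rangle=1$ form a compact subset of $\{0,1\}^{\Z}$, and the objective is continuous. So a minimal relation exists whenever this set is nonempty. Now let $q$ lie in a $Z$-check of a reduced system. Applying (R2) to $e=\{q\}$ gives a set $y$ that flips only $Z$-checks through $q$, together with a relation minimal for $y$. Every relation $c$ with $\langle y,c\rangle=1$ covers $q$.
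\end{rem}

\section{Properties of Minimal Relations}
Throughout this section the check system is reduced. We begin with the counterpart of the expansion lemma for minimal repair graphs in \cite{SY}.

\begin{lem}\label{cut}
Let a minimal relation $c$ be partitioned into subfamilies $c_1$ and $c_2$. If $|\Sigma c_1|\le4$, then $|c_1|\le1$ or $|c_2|\le1$.
\end{lem}
\begin{proof}
Let $c$ be minimal for $y$, and put $h=\Sigma c_1=\Sigma c_2$. Let $H=\{h\}$ if $h\neq\emptyset$, and let $H=\emptyset$ otherwise. By (R1), both $c_1+H$ and $c_2+H$ are relations. Their sum is $c$, so we may assume $\langle y,c_1+H\rangle=1$.

Every qubit of $h$ is covered by $c_2$. Hence, for every $q$,
$$\deg_{c_1+H}(q)\le\deg_{c_1}(q)+\deg_H(q)\le\deg_c(q).$$
By minimality, equality holds everywhere. So the members of $c_2$ have total size $|h|\le4$. Each has size at least three, and therefore $|c_2|\le1$.
\end{proof}

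\begin{cor}\label{simple}
For a minimal relation $c$, the following hold.
\begin{itemize}
\item[1)] $c$ is infinite.
\item[2)] Two members of $c$ share at most one qubit.
\item[3)] If $q$ lies in a check of the other type, then $\deg_c(q)\in\{0,2\}$.
\end{itemize}
\end{cor}
\begin{proof}
1) follows from \eqref{finite}. Two members sharing two or more qubits have a sum of size at most four, which contradicts 1) and Lemma \ref{cut}. This gives 2). For 3), let $A\ni q$ be a check of the other type. Each member of $c$ through $q$ contains another qubit of $A$, and these qubits are distinct by 2). So $\deg_c(q)\le3$. This degree is even because $c$ is a relation.
\end{proof}

Let $c$ be a minimal $Z$-relation and $c'$ a minimal $X$-relation. Suppose that the set $\Omega$ of qubits covered by both is nonempty. By Corollary \ref{simple}, we can regard $\Omega$ as the edge set of a simple graph whose vertices are the members of $c'$ that meet $\Omega$.

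For $B\in c$, the set $B\cap\Omega$ has even degree at every vertex and has at most four edges. If it is nonempty, it is therefore a triangle or a $4$-cycle, and we attach a face $B$ along it. Each edge lies in exactly two faces. Exchanging the roles of $c$ and $c'$ shows that the faces around each vertex form a single cycle of length three or four. We have thus built a surface without boundary.

Let $K$ be a connected component of this surface, with edge set $E(K)$. Let $v_3$ be its number of vertices of degree three and $f_3$ its number of triangular faces. A qubit that belongs to a vertex or face of $K$ but not to $E(K)$ is called \emph{spare}. Only the vertices and faces counted by $v_3$ and $f_3$ can have a spare qubit, and each has at most one.

We use the theorem of Cohn-Vossen \cite{CV,SST}. It states that a complete, connected, noncompact Riemannian surface of nonnegative curvature has total curvature at most $2\pi$. Moreover, such a surface is homeomorphic to the plane unless it is a flat cylinder or a flat M\"obius band.

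\begin{lem}\label{surface}
The surface $K$ has the following properties.
\begin{itemize}
\item[1)] $K$ is infinite and $v_3+f_3\le4$. Either $K$ is a plane, or $v_3+f_3=0$ and $K$ is a cylinder or a M\"obius band.
\item[2)] At most one member of $c$ is not a face of $K$, and at most one member of $c'$ is not a vertex of $K$.
\end{itemize}
\end{lem}
\begin{proof}
Join the center of each face to the midpoints of its edges, and make each resulting quadrilateral a unit square. This gives a complete metric that is flat except for $v_3+f_3$ cone points of angle $3\pi/2$. Round off each cone point by a small convex cap. We obtain a complete smooth metric with nonnegative curvature and total curvature $(v_3+f_3)\pi/2$.

Suppose that $K$ is finite. The Gauss--Bonnet theorem gives $v_3+f_3\le8$, so by symmetry we may assume $v_3\le4$. The sum of the vertices of $K$, taken as checks, consists of spare qubits. Hence it has size at most four. But $K$ has at least three vertices, and infinitely many members of $c'$ are not vertices of $K$. This contradicts Lemma \ref{cut}. So $K$ is infinite, and the theorem of Cohn-Vossen gives 1).

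The vertices of $K$ now form an infinite subfamily of $c'$ whose sum has size at most four. The same holds for the faces and $c$. Lemma \ref{cut} gives 2).
\end{proof}

\begin{lem}\label{short}
Let $B\in\Z$. If $\gamma=B\cap E(K)$ is nonempty and has even degree at every vertex of $K$, then $B\in c$.
\end{lem}
\begin{proof}
The set $\gamma$ is a triangle or a $4$-cycle, so $t=B\setminus\gamma$ has size at most one. By Lemma \ref{surface}, there are two cases.

Case 1: $\gamma$ separates $K$. Let $F_1$ and $F_2$ be the families of faces on its two sides. Then $\Sigma F_i=\gamma+s_i$, where $s_i$ consists of spare qubits and $|s_i|$ is at most the number of triangles in $F_i$. The set $t+s_i=B+\Sigma F_i$ is a sum of checks. By (R1), it is empty or has size at least three.

If $t+s_i$ is empty for some $i$, then both $F_i$ and $c\setminus F_i$ sum to $B$. By Lemma \ref{cut}, one of them equals $\{B\}$, and so $B\in c$.

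Otherwise $|t|+|s_i|\ge3$ for $i=1,2$. Since $f_3\le4$, we get $|t|=1$, and each side has exactly two triangles. Then $|\gamma|=3$ and $K$ is a plane, so one side is finite. The sum of the face lengths on that side is even, and it is congruent to $|\gamma|$ modulo two. This is a contradiction.

Case 2: $K$ is a M\"obius band, $v_3+f_3=0$, and $\gamma$ is one-sided. Draw a closed curve close to $\gamma$ that avoids the vertices, is transverse to the edges, and crosses $\gamma$ exactly once. Let $e$ be the set of edges that it crosses an odd number of times. Then $e$ flips $B$ and flips no face of $K$. Each edge of $e$ has an end on $\gamma$, so $e$ is a probe.

There are no spare qubits in this case. So for each $B'\in Y(e)$, the set $B'\cap E(K)$ is a cycle of length three or four. It is flipped by $e$, and hence it represents the nonzero element of $H_1(K;\mathbb F_2)=\mathbb F_2$. Consequently $B+B'$ agrees on $E(K)$ with a finite sum of faces. The difference is a sum of checks of size at most two, so it is empty by (R1).

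It follows that a set $y$ orthogonal to $\Z\setminus Y(e)$ flips either all or none of $Y(e)$. Every $Z$-relation $c^*$ contains an even number of members of $Y(e)$, because $e$ is finite and $e\cdot\Sigma c^*=0$. Hence $\langle y,c^*\rangle=0$ for all such $y$ and $c^*$, contrary to (R2). So Case 2 does not occur.
\end{proof}

Call a qubit \emph{live} if it lies in checks of both types. Call it \emph{regular} if, for each type, it lies in exactly two checks of that type and these two checks share no other qubit.

\begin{thm}\label{rigid}
Every live qubit of a reduced system is regular.
\end{thm}
\begin{proof}
Let $q$ be live. By Remark \ref{exist}, it is covered by a minimal $Z$-relation $c$ and a minimal $X$-relation $c'$. Let $K$ be the component of their surface that contains $q$.

We first show that a spare qubit $f$ of a vertex of $K$ lies in no $Z$-check. Note that $c'$ covers $f$ and $c$ does not. Suppose that $f$ lies in a $Z$-check. Remark \ref{exist} gives a set $y$ that flips only $Z$-checks through $f$, and a $Z$-relation $c''$ minimal for $y$. Let $K'$ be the component containing $f$ of the surface of $c''$ and $c'$.

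By Lemma \ref{surface}, each of $E(K)$ and $E(K')$ contains all but finitely many of the qubits covered by $c'$. So these two sets differ in finitely many qubits. By the same lemma, all but finitely many members of $c''$ are contained in $E(K')$. Hence all but finitely many are contained in $E(K)$. A $Z$-check contained in $E(K)$ has even degree at every vertex, so it belongs to $c$ by Lemma \ref{short}. Thus $c''\setminus c$ is finite. Exchanging $K$ and $K'$ shows that $c\setminus c''$ is finite. Now \eqref{finite} gives
$$\langle y,c\rangle=\langle y,c''\rangle=1.$$
So $c$ covers $f$, a contradiction.

Let $B$ be any $Z$-check through $q$. We have shown that $A\cap B\subseteq E(K)$ for every vertex $A$ of $K$. So $B\cap E(K)$ has even degrees, and $B\in c$ by Lemma \ref{short}. By Corollary \ref{simple}, there are exactly two such checks, and they share only $q$. The same argument applies to the $X$-checks.
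\end{proof}

\begin{exam}
Put qubits on the edges of the infinite square grid, with vertices as $X$-checks and squares as $Z$-checks. Let $y$ be the set of edges crossed by a ray of the dual grid that starts in a square through $q$. Then $y$ flips only that square, and the family of all squares is minimal for $y$.

Now roll the grid into a tube of circumference four. Property (R1) forces each ring of four edges to be a $Z$-check, so an edge $q$ of a ring lies in three $Z$-checks. Theorem \ref{rigid} says that (R2) must fail, and it does. The ring through $q$, either neighboring ring, and the four squares between them sum to zero. So a set $y$ that flips only checks through $q$ flips all three or none. Either $y$ or $y+\{q\}$ is then orthogonal to $\Z$.
\end{exam}

\section{Bound of Code Length}
The following theorem is our main result.

\begin{thm}\label{main}
There is an absolute constant $C$ such that every $[[n,k,d]]$ CSS code of check weight four satisfies $kd^2\le Cn$.
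\end{thm}

The proof has two steps. We first pass to a system whose qubits are the edges of two graphs, and then bound the length of such a system.

\begin{defn}
A marked system is \emph{graphic} if every qubit lies in one or two checks of each type, and two checks of the same type share at most one qubit. Here checks are counted as members of indexed families.
\end{defn}

\subsection{Reduction to Graphic Systems}
\begin{lem}\label{compact}
There is an absolute constant $R$ with the following property. If $q$ is live but not regular in a state of a normal code, then some probe that meets $N_R(q)$ is $R$-repairable for $\X$ or for $\Z$.
\end{lem}
\begin{proof}
Otherwise there is a counterexample for every $R$. Root each one at $q$. Record the checks of the code, the checks of the state, and the probes that define the state. Degrees are bounded, so for each radius there are only finitely many possibilities for these data around the root. By a diagonal argument, a subsequence stabilizes on the ball of every fixed radius. In the limit, the checks of the states form a check system $(\X,\Z)$ whose root is live but not regular. We show that this system is reduced, which contradicts Theorem \ref{rigid}.

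Let $h$ be the sum of a subfamily of $\Z$, with $1\le|h|\le4$. Then $h$ is orthogonal to every $X$-check of the limiting code and to every probe that defines $\Z$. These conditions involve a finite ball, so they hold far enough along the subsequence. There $h\in S_Z$, because the distance of a normal code is at least five. Hence $h$ is a check of the state. This proves (R1).

Let $e$ be a probe of $(\X,\Z)$ with $Y(e)\ne\emptyset$. Far enough along the subsequence, $e$ is a probe of the code and meets $N_R(q)$, so it is not $R$-repairable. Thus some set $y_R$ is orthogonal to $\Z_R(e)\setminus Y(e)$, while its vector of products with $\Z_R(e)$ is not that of any subset of $N_R(e)$. By linear duality, there is $c_R\subseteq\Z_R(e)$ with
$$(\Sigma c_R)\cap N_R(e)=\emptyset,\qquad \sum_{B\in c_R\cap Y(e)}y_R\cdot B=1.$$
Pass to a further subsequence on which $y_R$ and $c_R$ converge pointwise. Since $Y(e)$ is finite, their limits satisfy (R2). The arguments for $\X$ are the same.
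\end{proof}

\begin{lem}\label{tographic}
There are absolute constants $C_0$ and $d_0$ such that every normal $[[n,k,d]]$ code with $d\ge d_0$ yields a graphic system with at most $n$ qubits, the same $k$, and distance at least $d/C_0$.
\end{lem}
\begin{proof}
Let $R$ be as in Lemma \ref{compact}. Since degrees are bounded, there are absolute constants $L,J,T$ with the following properties.
\begin{itemize}
\item $|N_R(e)|\le L$ for every probe $e$.
\item The probes can be colored with $J$ colors so that distinct probes of one color are at distance more than $2R+1$.
\item Fewer than $T$ checks meet any ball $N_{2R+3}(q)$.
\end{itemize}
A \emph{sweep} consists of $2J$ steps, one for each color and type. Each step applies Lemma \ref{drop} to all probes of that color that are currently $R$-repairable for that type. Start from the code itself and perform $T$ sweeps. Put $C_0=(L+1)^{2JT}$ and $d_0=(L+1)C_0$. The hypothesis $L<\delta$ then holds throughout, and the final distance is at least $d/C_0>1$.

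Let $q$ be live in the final state. It was live at all earlier times. Checks are never restored, so during some sweep no check that meets $N_{2R+3}(q)$ is deleted. The repairability of a probe that meets $N_R(q)$ depends only on these checks. If such a probe had been repairable at the start of that sweep, it would have been used in its turn, and one of these checks would have been deleted. So none was repairable, and $q$ was regular at that time by Lemma \ref{compact}. Afterwards it can only have lost checks.

Finally, restrict all checks and all $x_i,z_i$ to the live qubits, and discard empty checks. Since the distance exceeds one, every qubit of $x_i$ lies in a member of $\X$, and every qubit of $z_i$ lies in a member of $\Z$. Hence the intersections $A\cap B$, $A\cap z_j$, $x_i\cap B$ and $x_i\cap z_j$ consist of live qubits, for all $A\in\X$ and $B\in\Z$. So the restriction is a marked system. Its distance is not smaller, since a set of live qubits keeps all its products. It is graphic by the preceding paragraph.
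\end{proof}

\subsection{Code Length for Graphic Systems}
The next proof counts the places where several regions meet, as in \cite{BPT}. The regions are carved from balls with random radii, a standard device for metrics with a packing bound (see \cite{GKL}).

\begin{lem}\label{graphic}
There is an absolute constant $C_1$ such that every graphic system with $n$ qubits and distance $\delta$ satisfies $k\delta^2\le C_1n$.
\end{lem}
\begin{proof}
Let $\Gamma_X$ be the graph on $\X\cup\{\infty\}$ in which each qubit joins its two $X$-checks, or joins its only $X$-check to $\infty$. Define $\Gamma_Z$ likewise. These graphs have no loops, and parallel edges occur only at $\infty$. A set is orthogonal to $\X$ exactly when it has even degrees in $\Gamma_X$.

Label a set $z$ by $\mu(z)=(x_i\cdot z)_i\in\mathbb F_2^k$, and label a walk by the sum of the labels of its edges. Every closed walk in $\Gamma_X$ of length less than $\delta$ has label zero. Similarly, no closed walk in $\Gamma_Z$ of length less than $\delta$ flips any $z_i$.

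The \emph{depth} of a qubit is the least distance from $\infty$ to one of its ends, taken over both graphs. It may be infinite. Suppose that $q$ has depth at least two and $q\in B\in\Z$. The set $B$ is an edge-disjoint union of cycles of $\Gamma_X$. The cycle through $q$ has length at most four, so it avoids $\infty$. It therefore has length at least three, and so it is all of $B$. The same holds with the types exchanged. Writing $G$ for the qubit graph, we obtain:

\begin{itemize}
\item[$(*)$] If $q$ has depth at least two, every check through $q$ is a triangle or a $4$-cycle in the graph of the other type. If $q'$ is adjacent to $q$ in $G$, then in both graphs each end of $q'$ is within distance one of an end of $q$.
\end{itemize}

In particular, depth changes by at most one along an edge of $G$. We need the following claim, which is proved in Appendix B.

\textbf{Claim 1}: There are absolute integers $M\ge10$ and $Q$ such that the following holds for all $r\ge1$. If $q$ has depth at least $Mr$, then any set of qubits within $G$-distance $4r$ of $q$, and at pairwise $G$-distance more than $r$, has size at most $Q$.

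Since $k\le n$, we may assume $\delta\ge10M$. Put $r=\lfloor\delta/(10M)\rfloor$, and call a qubit \emph{deep} if its depth is at least $Mr$.

\textbf{Step 1}: Construct random cells.

Choose a maximal set of deep qubits at pairwise $G$-distance more than $r$, and call its members \emph{centers}. For each center $p$, fix an end $o_p$ of $p$ in $\Gamma_X$. Put $o_\infty=\infty$. Choose, independently and uniformly,
$$t_p\in\{2r,\dots,3r-1\},\qquad t_\infty,u\in\{Mr,\dots,Mr+r-1\}.$$
List the balls of $\Gamma_X$ with centers $o_a$ and radii $t_a$ in a fixed order, with $a=\infty$ first. Let the \emph{cell} $V_a$ be the $a$th ball minus all earlier balls. Call a qubit \emph{void} if both of its ends in $\Gamma_Z$ are within distance $u$ of $\infty$.

A nonvoid qubit with an end outside $V_\infty$ is deep, so it is within $G$-distance $r$ of a center $p$. By $(*)$, its ends in $\Gamma_X$ are within distance $r+1\le t_p$ of $o_p$. Hence both ends of every nonvoid qubit lie in cells. For $a\ne b$, let $D_{ab}$ be the set of nonvoid edges between $V_a$ and $V_b$. All these edges are deep. Call a $Z$-check \emph{special} if it is flipped by some $D_{ab}$.

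\textbf{Step 2}: Show that $k$ is at most four times the number of special checks.

For each $B\in\Z$ within distance $u$ of $\infty$ in $\Gamma_Z$, fix a shortest path $\omega_B$ from $\infty$ to $B$. Replace $z_j$ by $z_j+\sum_B(z_j\cdot\omega_B)B$. A void edge and the paths to its two ends form a closed walk of length at most $2u+1<\delta$. So the new $z_j$ contains no void edge. The system remains marked, with the same distance.

For each vertex $A\in V_a$, let $\pi(A)$ be the label of a fixed shortest path from $o_a$ to $A$. For a nonvoid edge $q$ with ends $A,A'$, put
$$\mu'(q)=\mu(q)+\pi(A)+\pi(A').$$
Closed walks of length at most $4(M+1)r+2<\delta$ have label zero. Hence $\mu'$ vanishes on edges inside a cell and takes a constant value $\mu_{ab}$ on $D_{ab}$. Since $z_j$ has even degrees in $\Gamma_X$, the terms $\pi(A)$ cancel, and
\begin{equation}\label{expand}
\mu(z_j)=\sum_{\{a,b\}}(z_j\cdot D_{ab})\,\mu_{ab}.
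\end{equation}

Suppose that $D_{ab}$ flips no $Z$-check, so that it has even degrees in $\Gamma_Z$. One of $a,b$ is a center $p$. A path of length at most $3r-1$ from $o_p$ avoids $\infty$, so every edge of $D_{ab}$ is within $G$-distance $3r$ of $p$. By $(*)$, the set $D_{ab}$ lies in a ball of radius $3r+1$ in $\Gamma_Z$. It is therefore a sum of closed walks of length at most $6r+3<\delta$, and it flips no $z_j$.

Thus a pair $\{a,b\}$ contributes to \eqref{expand} only if $D_{ab}$ flips a special check. The sets $D_{ab}$ are disjoint, so each special check accounts for at most four pairs. The vectors $\mu(z_j)$ form a basis of $\mathbb F_2^k$, which completes Step 2.

\textbf{Step 3}: Count the special checks.

Only a $Z$-check $B$ that contains a deep qubit can be special. Such a check is a triangle or a $4$-cycle in $\Gamma_X$. Say that a ball \emph{cuts} $B$ if it contains some but not all vertices of $B$. If $B$ is special, some ball cuts it. If only one ball cuts $B$ and $B$ has no void edge, then the vertices of $B$ lie in at most two cells. In that case $B$ meets every $D_{ab}$ in an even number of edges. So if $B$ is special, at least two of the following events occur:
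\begin{itemize}
\item the $a$th ball cuts $B$ (one event for each $a$);
\item $B$ has both void and nonvoid edges.
\end{itemize}
These events depend on different radii, so they are independent. The vertices of $B$ are at pairwise distance at most two, so a given ball cuts $B$ with probability at most $2/r$. The last event requires $u$ to equal the distance from $\infty$ to $B$ in $\Gamma_Z$, which has probability at most $1/r$.

A center whose ball can cut $B$ is within $G$-distance $3r+1\le4r$ of a fixed deep qubit of $B$. By Claim 1, at most $Q+2$ of the events have positive probability. Hence $B$ is special with probability at most $2(Q+2)^2/r^2$. Since $|\Z|\le2n$, taking expectations in Step 2 gives
$$k\le16(Q+2)^2\,n/r^2.$$
The lemma follows from $r\ge\delta/(20M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $d<\max\{20,4d_0\}$, the bound follows from $k\le n$. Otherwise, Lemmas \ref{normal} and \ref{tographic} give a graphic system with at most $n$ qubits, the same $k$, and distance at least $d/(4C_0)$. Lemma \ref{graphic} then gives $kd^2\le16C_0^2C_1n$.
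\end{proof}

\subsection{Code Length for Codes with Two Pauli Types per Qubit}
\begin{cor}\label{two}
Let an $[[n,k,d]]$ stabilizer code have generators of weight at most four that act on each qubit by at most two of $X,Y,Z$. Then $kd^2\le Cn$.
\end{cor}
\begin{proof}
After single-qubit Clifford operations, no generator contains $Y$. So each generator has the form $X^uZ^v$ with $u\cap v=\emptyset$. We use the doubling construction of \cite{KP}: on $2n$ qubits, take the $X$-checks $(u,v)$ and the $Z$-checks $(v,u)$. They are orthogonal and have size at most four, and they define a CSS code of dimension $2k$.

A vector $(a,b)$ is a nontrivial logical operator of type $X$ exactly when $X^aZ^b$ is a nontrivial logical operator of the original code. The same holds for $(b,a)$ and type $Z$. Hence the new distance is at least $d$, and Theorem \ref{main} applies.
\end{proof}

\section{Code Construction}
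Known constructions show that Theorem \ref{main} cannot be improved in order, and that it cannot be extended to larger check weight.

\begin{thm}
For all $k\ge1$ and $d\ge2$, the least length $n(k,d)$ of a CSS code with check weight four, dimension $k$ and distance at least $d$ satisfies
$$kd^2/C\le n(k,d)\le kd^2.$$
Moreover, five is the least check weight of a family of CSS codes with unbounded $kd^2/n$. It is also the least check weight of a family with unbounded $d/\sqrt n$, and of an asymptotically good family.
\end{thm}
\begin{proof}
The lower bounds follow from Theorem \ref{main}. For the upper bound on $n(k,d)$, take $k$ copies of the $[[d^2,1,d]]$ rotated surface code \cite{BMD,Wei}.

For check weight five, start from asymptotically good CSS codes whose check weights and qubit degrees are at most a constant $w$ \cite{PK}. By \cite[Theorem 1.1]{HLL}, such an $[[n,k,d]]$ code can be converted into an $[[O(nw^2\log w),k,\Omega(dw)]]$ CSS code of check weight five. The resulting family is asymptotically good.
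\end{proof}

\section{Conclusions}
We have shown that the optimal length of CSS codes with check weight four is $\Theta(kd^2)$. At this check weight, long-range connections improve on the surface code by at most a constant factor.

Two problems remain open. The first is conjecture \eqref{conj} when some qubits are acted on by all three Pauli operators. In that case two members of a minimal relation can share two qubits, so Corollary \ref{simple} does not carry over. The second is the best value of $C$. Our proof gives no explicit value, because Lemma \ref{compact} uses compactness.

\appendices
\section{Proof of Lemma \ref{normal}}
Give each qubit $q$ an $X$-cost $\xi(q)$ and a $Z$-cost $\zeta(q)$, both initially one. The cost of an operator is the sum of the costs, of its own type, of its qubits. We remove stabilizers of size one or two while keeping $k$ fixed and maintaining three properties.
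\begin{itemize}
\item[(i)] $S_X$ and $S_Z$ are spanned by elements of cost at most four.
\item[(ii)] Every nontrivial logical operator has cost at least $d$.
\item[(iii)] Costs are positive integers, and $\min\{\xi(q),\zeta(q)\}\le4$ for every $q$.
\end{itemize}
By symmetry, it is enough to treat stabilizers of type $X$.

Case 1: $\{q\}\in S_X$. No element of $S_X^\perp$ contains $q$. Deleting the coordinate $q$ preserves $k$ and (i)--(iii).

Case 2: $\{p,q\}\in S_X$. Every element of $S_X^\perp$ has equal entries at $p$ and $q$. Replace $p,q$ by one qubit $t$. The entry at $t$ of an $X$-vector is the sum of its two old entries. The entry at $t$ of a $Z$-vector in $S_X^\perp$ is their common value. These maps preserve inner products. Both $n$ and $\dim S_X$ drop by one, and $\dim S_Z$ is unchanged. Put
$$\xi(t)=\min\{\xi(p),\xi(q)\},\qquad\zeta(t)=\zeta(p)+\zeta(q).$$
The cost of a stabilizer does not increase, so (i) holds. Every nontrivial logical operator of the new code lifts to one of the old code with the same cost, so (ii) holds. The qubit $p$ lies in some spanning element of $S_X$. Hence $\xi(t)\le\xi(p)\le4$, and (iii) holds.

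Each step removes a qubit, so the process ends with no stabilizer of size one or two. Consider a remaining qubit $q$, and suppose by (iii) and symmetry that $\xi(q)\le4$. The $X$-vector $\{q\}$ is not a stabilizer. By (ii), it is not a nontrivial logical operator either. So $q$ lies in a spanning element of $S_Z$, and $\zeta(q)\le4$ by (i).

All costs therefore lie between one and four. By (i), the final code has check weight four. By (ii), its distance is at least $d/4\ge5$. Hence it is normal. \hfill$\square$

\section{Proof of Claim 1}
Take a unit square for each qubit of depth at least two. Label its corners in cyclic order by $A,B,A',B'$, where $A,A'$ are its $X$-checks and $B,B'$ are its $Z$-checks. By $(*)$, the check $B$ is a simple cycle through the vertex $A$ of $\Gamma_X$, so $|A\cap B|=2$. Glue the sides labeled $AB$ of these two qubits whenever both squares are present.

Every corner of a square of depth at least three is surrounded by a single cycle of three or four squares. So the interior $W$ of the union of the squares of depth at least three is a surface. It is flat except for cone points of angle $3\pi/2$. Two of these squares touch exactly when their qubits are adjacent in $G$. The centers of touching squares are at distance at most $\sqrt2$, and squares that do not touch are at distance at least $1/2$.

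Round off all cone points by copies of one small convex cap. This changes lengths by at most an absolute factor and gives a smooth metric of nonnegative curvature. Hence there is an absolute constant $\kappa\ge1$ with two properties.
\begin{itemize}
\item A path of length $j$ in $G$ through qubits of depth at least four gives a curve of length at most $\kappa j$ between the centers of its end squares.
\item A curve in $W$ from the center of a square to a square at $G$-distance $j$ from it has length at least $j/\kappa$.
\end{itemize}

Choose an integer $M\ge9\kappa^2+8$. Let $p_1,\dots,p_m$ be the centers of the squares of a set as in Claim 1. The open balls of radius $\rho=r/(2\kappa)$ about these points are disjoint. All of them lie in the ball of radius $\rho'=9\kappa r$ about any one $p_i$. This larger ball meets only squares within $G$-distance $(9\kappa^2+4)r$ of $q$. These squares have depth at least four, so the ball has compact closure in $W$.

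The Bishop--Gromov inequality \cite{Petersen} states that, on a surface of nonnegative curvature, the areas of concentric balls of radii $\rho'\ge\rho$ have ratio at most $(\rho'/\rho)^2$, provided that the larger ball has compact closure. Apply it at the point $p_i$ whose small ball has the least area. We obtain $m\le(18\kappa^2)^2$, which proves the claim. \hfill$\square$

\end{document}
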